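# The universal Morse–Novikov complex of an integrable 1-form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farber associated to each closed Morse 1-form a chain complex over a Cohn localization of the group ring, with one generator for each zero. We prove this theorem for integrable 1-forms, which need not be closed or have any associated cohomology class. We also determine exactly when the localization is nonzero: this happens if and only if there is no null-homotopic closed transversal. The group ring then embeds in the localization, and the zeros satisfy the $L^2$-Morse inequalities. In particular, a closed manifold with a real-analytic codimension-one foliation has vanishing $L^2$-Betti numbers and vanishing signature.

## 1. Introduction

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge1$, and $\pi=\pi_1(M)$ acts on the left on the universal cover $\tilde M$. We write $C_*(\tilde M)$ for its cellular chain complex and $b_j^{(2)}(M)$ for its $L^2$-Betti numbers.

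### 1.1. Known results

Let $\xi\in H^1(M;\mathbb R)$. A square matrix over $\mathbb Z\pi$ is *$\xi$-negative* if $\xi(g)<0$ for every $g$ occurring in its entries.

**Theorem (Farber [F1]; Farber–Ranicki [FR] for integral $\xi$).** *Let $\omega$ be a closed Morse 1-form in the class $\xi$. Let $\rho:\mathbb Z\pi\to R$ be a ring homomorphism that makes $I+A$ invertible for every $\xi$-negative $A$. Then $R\otimes_{\mathbb Z\pi}C_*(\tilde M)$ is chain homotopy equivalent to a free complex with one generator of degree $j$ for each zero of index $j$.*

This is the general form of the "Novikov principle" in the survey [FS]. Later work studies the flow-line complex more closely [S] and shrinks its coefficient ring [P], still for closed forms.

Farber [F2] also proved the $L^2$-Morse inequalities for closed forms. This extended the Novikov–Shubin inequalities and Lück's vanishing theorem for fibrations over the circle [L1]. Chantraine and Murphy [CM] estimate the zeros of the special non-closed forms $df-f\theta$, with $\theta$ closed, using the Novikov homology of $[\theta]$. All these results depend on a class in $H^1(M;\mathbb R)$.

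For general codimension-one foliations there are two classical results. Thurston [T] showed that a smooth one exists whenever $\chi(M)=0$. Haefliger [H] showed that a real-analytic one has no null-homotopic closed transversal. The latter property forces $\pi$ to be infinite, that is, $b_0^{(2)}(M)=0$.

### 1.2. New results

An **integrable Morse form** is a smooth 1-form that can be written locally as $\omega=u\,df$, with $u>0$ smooth and $f$ a Morse function. These forms define the co-oriented codimension-one foliations with Morse singularities. The index of a zero is the index of $f$ there, and $c_j(\omega)$ denotes the number of zeros of index $j$. A *closed transversal* is a smooth loop $\gamma$ with $\omega(\dot\gamma)\neq0$ everywhere.

A piecewise smooth path $\gamma$ is *descending* if $\omega(\dot\gamma)\le0$. For $x,y\in\tilde M$, write $x\succ y$ if there is a descending path from $x$ to $y$ on which $\omega(\dot\gamma)$ is not identically zero. This relation is transitive and $\pi$-invariant.

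**Definition.** A matrix $A\in M_m(\mathbb Z\pi)$ is **$\omega$-negative** if there are $x_1,\dots,x_m\in\tilde M$ such that $x_i\succ gx_j$ whenever $g$ occurs in $A_{ij}$. Let $\Lambda_\omega$ be the Cohn localization of $\mathbb Z\pi$ that universally inverts $I+A$ for all $\omega$-negative $A$.

**Theorem A.** *Let $\omega$ be an integrable Morse form on $M$. Let $\rho:\mathbb Z\pi\to R$ make $I+A$ invertible for every $\omega$-negative $A$; for example, take $R=\Lambda_\omega$. Then $R\otimes_{\mathbb Z\pi}C_*(\tilde M)$ is chain homotopy equivalent to a complex of free $R$-modules whose basis in degree $j$ is indexed by the zeros of $\omega$ of index $j$.*

Theorem A contains Farber's theorem. Indeed, let $\omega$ be closed, and let $\Phi$ be a primitive on $\tilde M$, so that $\Phi(gx)=\Phi(x)+\xi(g)$. If $A$ is $\omega$-negative, there is $\delta>0$ with
$$\xi(g)\le\Phi(x_i)-\Phi(x_j)-\delta$$
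whenever $g$ occurs in $A_{ij}$. The same bound holds for $A^k$ with $k\delta$ in place of $\delta$, so $A^k$ is $\xi$-negative for large $k$. The matrix $I-(-A)^k$ is the product of $I+A$ and a matrix commuting with it. Hence Farber's hypothesis on $\rho$ implies ours.

For closed forms, the Novikov–Sikorav completion shows that the localization is nonzero. For integrable forms there is no period homomorphism with which to complete, so a different argument is needed. Let $\mathcal U(\pi)\supset\mathbb Z\pi$ be the algebra of operators affiliated with the group von Neumann algebra.

**Theorem B.** *For an integrable Morse form $\omega$, the following are equivalent.*

- *(a) There is no null-homotopic closed transversal.*
- *(b) For every $\omega$-negative $A$, the matrix $I+A$ is invertible over $\mathcal U(\pi)$.*
- *(c) The map $\mathbb Z\pi\to\Lambda_\omega$ is injective.*
- *(d) $\Lambda_\omega\ne0$.*

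No assumption is made on $\pi$, on the holonomy, or on the leaf space, which may be non-Hausdorff.

**Corollary C.** *If an integrable Morse form $\omega$ satisfies (a), then for every $k\ge0$,*
$$\sum_{j=0}^k(-1)^{k-j}c_j(\omega)\ \ge\ \sum_{j=0}^k(-1)^{k-j}b_j^{(2)}(M).$$
*In particular, $c_k(\omega)\ge b_k^{(2)}(M)$. If $M$ is oriented and $n=4k$, then $c_{2k}(\omega)\ge|\operatorname{sign}M|$.*

*For $n\ge3$, these conclusions hold for every real-analytic 1-form that satisfies $\omega\wedge d\omega=0$ and is transverse to the zero section.*

**Corollary D.** *Suppose $M$ has a smooth codimension-one foliation with no null-homotopic closed transversal, for example a real-analytic one. Then $b_j^{(2)}(M)=0$ for all $j$. If $M$ is oriented, its signature is zero.*

To my knowledge all four statements are new in this generality.

### 1.3. Examples and scope

1. Let $\Gamma\subset PSL_2(\mathbb R)$ be the $(2,3,7)$ triangle group. The manifold $\Gamma\backslash PSL_2(\mathbb R)$ is a homology sphere, so Farber's theorem reduces there to ordinary Morse theory. A left-invariant form whose kernel is a Borel subalgebra is analytic, integrable and nowhere zero. Theorems A and B show that $C_*(\tilde M)$ becomes contractible over the ring $\Lambda_\omega\supset\mathbb Z\pi$.

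2. Let $\Sigma_g$ be the closed oriented surface of genus $g\ge2$. The manifolds
$$\Sigma_g\times S^3\qquad\text{and}\qquad \mathbb{CP}^2\#\mathbb{CP}^2\#(S^1\times S^3)\#(S^1\times S^3)$$
have $\chi=0$ and infinite fundamental group. The first has $b_1^{(2)}=2g-2$, and the second has signature $2$. Thus neither has a real-analytic codimension-one foliation. Both have smooth ones by [T], so (a) cannot be omitted from Corollary C.

3. Integrability cannot be weakened. The definition of $\Lambda_\omega$ makes sense for any 1-form. If $\omega\wedge d\omega\ne0$ somewhere, the Carathéodory–Chow theorem closes up a short transversal arc by a nearby path tangent to $\ker\omega$. Then $x\succ x$ for some $x$, the matrix $A=(-1)$ is $\omega$-negative, and $\Lambda_\omega=0$.

### 1.4. Method and credits

We prove Theorem A by cancellation in the Mayer–Vietoris complex of a cover by flow boxes. The cancellation lemma is a variant of the chain collapse in [FR, F1].

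For Theorem B we extend $\succ$ to a random linear order with $\pi$-invariant law. The turn count used for this adapts ideas of Dicks–Šunić [DS] for trees and of Zhao [Z] for leaf spaces with invariantly ordered branching. Random choices remove the need for an orderability hypothesis. We then orthogonalize along the order, in the spirit of Arveson [Ar] and Linnell [Li], and apply mass transport [BLPS].

## 2. A cover adapted to the form

**Proposition 2.1.** *Suppose no point satisfies $x\succ x$. Then there are a free $\pi$-set $\mathcal A$ with finitely many orbits, an equivariant cover $(U_\alpha)_{\alpha\in\mathcal A}$ of $\tilde M$ by relatively compact open sets, and an equivariant family of points $x_\alpha\in\tilde M$, with the following properties.*

1. *Every intersection $U_{\alpha_0}\cap\dots\cap U_{\alpha_k}$ has finitely generated total homology.*
2. *If $\alpha\ne\beta$ and $U_\alpha\cap U_\beta\ne\emptyset$, then $x_\alpha\succ x_\beta$ or $x_\beta\succ x_\alpha$.*
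3. *Put $U_\alpha^-=U_\alpha\cap\bigcup_{x_\beta\prec x_\alpha}U_\beta$. Each zero of $\omega$, of index $j$ say, corresponds to its own orbit of indices $\alpha$, for which $H_*(U_\alpha,U_\alpha^-)$ is $\mathbb Z$ concentrated in degree $j$. For all other $\alpha$ this relative homology vanishes.*

**Proof.** *Step 1: boxes around the zeros.* Choose disjoint Morse charts about the zeros, with coordinates $(y,z)\in\mathbb R^j\times\mathbb R^{n-j}$ and $f=-|y|^2+|z|^2$. Choose a vector field $v$ equal to $(y,-z)$ in these charts, with $\omega(v)<0$ away from the zeros. Let $\varphi_t$ be its flow. In each chart the function $q=|y|^2|z|^2$ is constant on orbits, and
$$df(v)=-2\sqrt{f^2+4q}.\tag{1}$$

Every nonconstant periodic orbit meets the complement of the charts, which is a compact set where $v\neq 0$. So we can fix $T>0$ such that no nonconstant orbit has period at most $4T$.

Choose $\eta>0$ small, then $\varepsilon>0$ much smaller, and then $\varepsilon'>\varepsilon$ close to $\varepsilon$. In the chart at a zero $p$, put
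$$B_p=\{-2\varepsilon<f<\varepsilon,\ q<\eta\},$$
$$K_p=\{|f|\le\varepsilon,\ q\le\eta\},\qquad N_p=\{-\varepsilon<f<\varepsilon',\ q<\eta\}.$$
These sets have compact closure in the chart. By (1), we can arrange that orbits cross each of the sets
$$\{|f|\le\varepsilon,\ q=\eta\}\qquad\text{and}\qquad\{\varepsilon\le f\le\varepsilon',\ q\le\eta\}$$
in time less than $T/2$. Write $K=\bigcup K_p$ and $N=\bigcup N_p$.

Call $B_p$ a *Morse box*, with *top* $\{f=\varepsilon,\ q<\eta\}$. It is star-shaped about $p$. Its *bottom* $\{f=-2\varepsilon,\ q<\eta\}$ is diffeomorphic to $S^{j-1}\times\mathbb R^{n-j}$, where $S^{-1}=\emptyset$.

*Step 2: regular boxes.* Through any point outside $K$ there is a small closed $(n-1)$-disc $\Delta$, contained in a leaf and disjoint from $K$, such that the flow embeds $\Delta\times[-T,2T]$ in $M$. For a smaller concentric open disc $D$, call the image of $D\times(0,T)$ a *regular box*, with *top* $D$.

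Every point of $M\setminus N$ flows to a point outside $K$ at some time in $(0,T)$. This is because a point of $K_p\setminus N_p$ has $f=-\varepsilon$ or $q=\eta$. Reaching a given top during a given open time interval is an open condition. By compactness, there are finitely many regular boxes and a number $T_0\in(T/2,T)$ such that:

- (i) every point of $M\setminus N$ reaches a top at some time in $(0,T_0)$;
- (ii) in each chart, every point of $\{f=-\varepsilon,\ q\le\eta\}$ reaches a top at a positive time before it reaches the level $f=-2\varepsilon$;
- (iii) the closed tops of regular boxes miss $K$, and orbits take longer than $T_0$ to cross a regular box.

For each regular box we may slightly change the plaque containing its top, the radius of its side, and the time defining its bottom. Small changes preserve (i)–(iii), again by compactness. Each change moves one face through the level sets of a submersion.

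Start with the faces of the Morse boxes, which are already in general position, and fix the other faces one at a time. By Sard's theorem, each new face, slightly extended, can be made transverse to every intersection of the previous ones.

All faces are now in general position. Every intersection of boxes is therefore the interior of a compact manifold with corners. The closed tops are pairwise disjoint, since all of them are tangent to $\ker\omega$.

*Step 3: the boxes cover $M$.* An orbit enters a box exactly when it crosses the top of that box. Moreover:

$(*)$ *Every passage of an orbit through a box that ends in finite time contains a point of some top.*

For a Morse box this is (ii). A passage through a regular box begins at a point outside $K$. That point lies in $M\setminus N$ or in some $\{\varepsilon<f<\varepsilon',\ q<\eta\}$. In either case it reaches a top at a time in $(0,T_0)$, and (iii) gives $(*)$.

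The times at which an orbit crosses tops form a closed discrete set. Hence $(*)$ implies:

$(**)$ *If the orbit of $x$ crosses a top at a negative time, then it stays in the box with the most recently crossed such top from that crossing up to and including time $0$.*

Suppose instead that the orbit of $x$ crosses no top at a negative time. By (i), $\varphi_{-t}(x)\in N$ for all $t\ge T$. So $\varphi_{-t}(x)$ tends to a zero $p$, and lies in $B_p$ for large $t$. By $(*)$, $x\in B_p$. Thus the boxes cover $M$.

*Step 4: the order.* Let the $U_\alpha$ be the lifts of the boxes to $\tilde M$. Property 1 follows from general position. Choose $x_\alpha$ equivariantly: take the zero for a Morse box, and any point of the top for a regular box.

For $x\in U_\alpha$, let $\tau_\alpha(x)\in(0,\infty]$ be the time since its orbit last entered $U_\alpha$. If $x\in U_\alpha\cap U_\beta$ and $\alpha\ne\beta$, then $\tau_\alpha(x)\ne\tau_\beta(x)$, because distinct tops are disjoint and distinct Morse boxes are disjoint. We claim that
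$$\tau_\alpha(x)>\tau_\beta(x)\quad\Longrightarrow\quad x_\alpha\succ x_\beta.\tag{2}$$

The point $x'=\varphi_{-\tau_\beta(x)}(x)$ lies in $U_\alpha$ and on the top of $U_\beta$. There is a descending path from $x'$ to $x_\beta$: it runs within the top if $U_\beta$ is regular, and radially if $U_\beta$ is a Morse box. So it suffices to show $x_\alpha\succ x'$.

If $U_\alpha$ is regular, move within its top and then follow the flow to $x'$. If $U_\alpha$ is a Morse box, then $U_\beta$ is regular, so $f(x')<-\varepsilon$ by (iii), and the radial path works. This proves (2), and with it property 2.

*Step 5: relative homology.* Since $\succ$ is a strict partial order, (2) is an equivalence. Together with $(**)$, this shows that $x\in U_\alpha$ belongs to $U_\alpha^-$ exactly when its orbit has crossed a top at an earlier time of its current passage through $U_\alpha$. By $(*)$, the open set $U_\alpha^-$ meets every passage that ends in finite time in a nonempty final interval.

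We use the following elementary fact. If $E$ is a manifold and an open subset of $E\times\mathbb R$ meets each vertical line in a nonempty interval, then its projection to $E$ is a homotopy equivalence. Indeed, a partition of unity gives a section, and the subset retracts linearly onto it.

For a regular box, both $U_\alpha$ and $U_\alpha^-$ project in this way to the bottom disc. The relative homology is therefore zero.

For a Morse box, the set $B_p\cap\{y=0\}$ lies in $K_p$ and meets no top. So it is disjoint from $U_\alpha^-$. All other orbits leave through the bottom, which gives $U_\alpha^-\simeq S^{j-1}$. Since $U_\alpha$ is contractible, property 3 follows. ∎

## 3. Proof of Theorem A

For graded summands $P,Q$ of a chain complex, write $d_{QP}:P\to Q$ for the corresponding component of the differential.

**Lemma 3.1 (cancellation).** *Let a chain complex over any ring decompose as $C=P\oplus Q\oplus F$ as a graded module. Suppose $\gamma=d_{QP}:P_k\to Q_{k-1}$ is an isomorphism for every $k$. Then $C$ is chain homotopy equivalent to $F$ with the differential*
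$$d_{FF}-d_{FP}\,\gamma^{-1}d_{QF}.\tag{3}$$

**Proof.** Since $\gamma$ is an isomorphism, $d$ is injective on $P$ and $C=P\oplus dP\oplus F$. The subcomplex $P\oplus dP$ is contractible and is a direct summand in each degree. Hence $C\to C/(P\oplus dP)\cong F$ is a chain homotopy equivalence. In the quotient, $b\in Q$ equals $-d_{FP}\gamma^{-1}b$. This gives (3). ∎

**Lemma 3.2 (splitting).** *Let $E$ be a complex of free abelian groups with finitely generated total homology. Then $E=P\oplus Q\oplus F$, where $d$ maps $P$ isomorphically onto $Q$ and $F$ is a finitely generated subcomplex. If $H_*(E)$ is free, one can take $F\cong H_*(E)$.*

**Proof.** Let $Z_k$ and $B_k$ be the cycles and boundaries. Choose a finitely generated direct summand $Z'_k$ of $Z_k$ that maps onto $H_k(E)$, isomorphically when $H_k(E)$ is free. Correct a basis of a complement by elements of $Z'_k$ to obtain a complement $Q_k\subset B_k$. Then $B_k=Q_k\oplus(B_k\cap Z'_k)$. Choose a section $s:B_k\to E_{k+1}$ of $d$, and put
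$$P_{k+1}=s(Q_k),\qquad F_{k+1}=Z'_{k+1}\oplus s(B_k\cap Z'_k).\qquad∎$$

**Proof of Theorem A.** If $x\succ x$ for some $x$, then $(-1)$ is $\omega$-negative. So $R=0$ and there is nothing to prove. Otherwise take the cover of Proposition 2.1, and write $\alpha\succ\beta$ for $x_\alpha\succ x_\beta$.

*The Mayer–Vietoris complex.* By property 2, the simplices of the nerve are the chains $\sigma=(\alpha_0\succ\dots\succ\alpha_k)$ with $U_\sigma=\bigcap_i U_{\alpha_i}\neq\emptyset$. The group $\pi$ permutes them freely, with finitely many orbits. Let $S_*$ denote singular chains, and form
$$C=\bigoplus_\sigma S_{*-\dim\sigma}(U_\sigma),\qquad d=\delta+(-1)^{\dim\sigma}\partial .$$
Here $\delta$ is the alternating sum of the maps induced by deleting a vertex.

The augmentation $C\to S_*(\tilde M)$ is a homology isomorphism, as it is for any open cover [BT, §15]. Both sides are nonnegatively graded free $\mathbb Z\pi$-complexes. Hence $C\simeq C_*(\tilde M)$.

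Write $C=\bigoplus_\alpha C^\alpha$, where $C^\alpha$ collects the terms with $\alpha_0=\alpha$. Call a map between modules decomposed in this way *triangular* if it sends the $\alpha$-summand into the sum of the $\alpha$-summand and the summands with index $\beta\prec\alpha$. Triangular maps are closed under composition, and taking diagonal parts respects composition.

The differential $d$ is triangular. Its diagonal block $d^\alpha$ omits only the term that deletes $\alpha_0$. Up to signs, $(C^\alpha,d^\alpha)$ is the mapping cone of the augmentation from the Mayer–Vietoris complex of the cover $\{U_\alpha\cap U_\beta\}_{\beta\prec\alpha}$ of $U_\alpha^-$ to $S_*(U_\alpha)$. Therefore
$$H_*(C^\alpha,d^\alpha)\cong H_*(U_\alpha,U_\alpha^-).\tag{4}$$

*First cancellation, over $\mathbb Z\pi$.* By property 1, we can apply Lemma 3.2 to $S_*(U_\sigma)$ for one $\sigma$ in each orbit, and then translate. This gives $C=P\oplus Q\oplus C'$ with $C'$ finitely generated and free over $\mathbb Z\pi$.

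We have $d_{QP}=\gamma_0+\gamma_1$, where $\gamma_0=\pm\partial$ is an isomorphism preserving each $\sigma$, and $\gamma_1$ lowers $\dim\sigma$. So $\gamma_0^{-1}\gamma_1$ is nilpotent, and $d_{QP}$ has a triangular inverse given by a finite geometric series.

Lemma 3.1 gives $C\simeq C'=\bigoplus_\alpha C'^\alpha$, with a triangular differential. Taking diagonal parts in (3) shows that its diagonal blocks arise from the complexes $(C^\alpha,d^\alpha)$ by the same cancellation. Thus (4) also holds for $C'$.

*Second cancellation, over $R$.* Apply Lemma 3.2 equivariantly to the diagonal complexes $C'^\alpha$. Their homology is free by (4) and property 3. We obtain $C'=P'\oplus Q'\oplus F$, where $F$ is $\mathbb Z\pi$-free with one generator of degree $j$ for each zero of index $j$.

Fix a degree $k$. Choose $\mathbb Z$-bases of $P'^\alpha_k$ for orbit representatives $\alpha$. Together they form a finite $\mathbb Z\pi$-basis $e_1,\dots,e_m$ of $P'_k$, with $e_i\in P'^{\alpha_i}_k$. Their images $e_i'$ under the diagonal differential form a basis of $Q'_{k-1}$. Triangularity gives
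$$d_{Q'P'}(e_i)=e'_i+\sum_jA_{ij}e'_j,$$
where $g$ occurs in $A_{ij}$ only if $x_{\alpha_i}\succ gx_{\alpha_j}$. So $A$ is $\omega$-negative, and $d_{Q'P'}$ becomes invertible over $R$.

Lemma 3.1 now shows that $R\otimes_{\mathbb Z\pi}C'$ is chain homotopy equivalent to a complex with underlying module $R\otimes_{\mathbb Z\pi}F$. ∎

## 4. An invariant random order

An *invariant random order* on a countable $\pi$-set is a random linear order whose law is $\pi$-invariant.

**Proposition 4.1.** *Suppose $\omega$ has no null-homotopic closed transversal. Let $x_1,\dots,x_m\in\tilde M$ and $X=\pi\times\{1,\dots,m\}$. There is an invariant random order on $X$ in which $(h,j)<(g,i)$ whenever $gx_i\succ hx_j$.*

The proof occupies this section. A *leaf* will mean a leaf of the foliation of $\tilde M$ with the zeros removed.

### 4.1. Walls

**Lemma 4.2.** *Each leaf meets each transversal arc at most once. All but countably many leaves are closed in $\tilde M$. The complement of a closed leaf $L$ has two components $L^-$ and $L^+$, named so that the co-orientation points into $L^+$. A descending path that starts in $L^-$ stays in $L^-$. One that ends in $L^+$ lies entirely in $L^+$.*

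**Proof.** In a co-oriented foliation, a transversal arc with both ends on one leaf can be closed up in that leaf and tilted into a closed transversal [CC, §3.3]. There are no closed transversals in $\tilde M$, so the first assertion holds. It follows that a leaf meets each foliation chart in at most one plaque. Thus it is a properly embedded hypersurface in the complement of the zeros.

Consider a round Morse ball about a zero. Every point with $f\ne0$ can be joined within its level set to the first $y$-axis or the first $z$-axis. These axes, with the origin removed, form at most four transversal arcs. So $f$ takes only finitely many values on the part of a given leaf in the ball.

A leaf accumulating at the zero must therefore meet the punctured cone $\{f=0\}\setminus\{0\}$, which has at most four components. There are countably many zeros, so only countably many leaves fail to be closed.

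A closed leaf is a properly embedded connected hypersurface in a simply connected manifold. By mod 2 intersection theory its complement has two components. Near a point of $L$ we can write $\omega=u\,df$ with $L^\pm=\{\pm f>0\}$. The function $f$ is nonincreasing along descending paths, which gives the last two assertions. ∎

Let $Y=\{gx_i:g\in\pi,\ 1\le i\le m\}$. A **wall** is a closed leaf disjoint from $Y$. All but countably many leaves are walls.

For $x\in Y$, let $L(x)$ be the side of the wall $L$ containing $x$. Let $W(x,y)$ be the set of walls separating $x$ from $y$. Give $L\in W(x,y)$ the *sign* $+1$ if $L(x)=L^-$, and $-1$ otherwise. Then
$$y\succ x\quad\Longrightarrow\quad W(x,y)\ne\emptyset\ \text{ and all its signs are }+1.\tag{5}$$
Indeed, a path witnessing $y\succ x$ contains a transversal arc. This arc meets uncountably many leaves, so it crosses a wall. Lemma 4.2 shows that this wall separates $x$ from $y$, and that no separating wall has sign $-1$.

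Distinct walls are disjoint and connected, so each lies on one side of the other. Let $L\neq L'$ belong to $W(x,y)$. If $L'\subset L(y)$, then the connected set $L(x)\cup L$ lies in $L'(x)$. If $L'\subset L(x)$, then $L\subset L'(y)$, and the same argument applies with the walls exchanged. Hence $W(x,y)$ is linearly ordered by inclusion of the sets $L(x)$. Exchanging $x$ and $y$ reverses the order and all signs.

**Lemma 4.3.** *The ordered set $W(x,y)$ is a finite union of consecutive intervals of constant sign.*

**Proof.** There are points $x=z_0,z_1,\dots,z_k=y$ of $\tilde M$ such that each consecutive pair is joined by a descending path in one direction or the other. To obtain them, use radial segments in foliation charts and Morse charts.

For $L\in W(x,y)$, let $i(L)$ be the least $i$ with $z_i\notin L(x)$. This is a nondecreasing function of $L$. By Lemma 4.2, the sign of $L$ is $-1$ if the path from $z_{i(L)-1}$ to $z_{i(L)}$ descends, and $+1$ if its reverse descends. So the sign depends only on $i(L)$. ∎

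### 4.2. Counting turns

By Lemma 4.3, a nonempty $W(x,y)$ has a first sign, a last sign, and finitely many *turns*. A turn is a cut $W(x,y)=W'\sqcup W''$ into nonempty initial and final segments at which the sign changes. Its *back region* and *front region* are
$$O'=\bigcup_{L\in W'}L(x),\qquad O''=\bigcup_{L\in W''}L(y).$$
These sets are nonempty and disjoint, hence distinct. The unions are nested. Therefore $O'$ is determined by any nonempty final segment of $W'$, and $O''$ by any nonempty initial segment of $W''$.

Let $\mathcal O$ be the set of all regions that occur for pairs of points of $Y$. It is a countable $\pi$-set. Fix any linear order on $\mathcal O$, not necessarily invariant. Give a turn the *value* $+1$ if $O'<O''$, and $-1$ otherwise. For $W(x,y)\ne\emptyset$, define
$$r(x,y)=\tfrac12(\text{first sign}+\text{last sign})+\sum_{\text{turns}}\text{value}.$$

Clearly $r(y,x)=-r(x,y)$. The first term is $\pm1$ when the number of turns is even, and $0$ when it is odd. Thus $r(x,y)$ is an odd integer.

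**Lemma 4.4.** *If each two of $x,y,z\in Y$ are separated by a wall, then*
$$r(x,y)+r(y,z)+r(z,x)=\pm1.$$

**Proof.** Let $W_x=W(x,y)\cap W(x,z)$, with its order and signs as seen from $x$. Define $W_y$ and $W_z$ similarly. Then $W(x,y)=W_x\sqcup W_y$, and likewise for the other pairs. In particular, at most one of the three sets is empty.

If $L\in W_x$ and $L'\in W_y$, then $z\in L'(x)\setminus L(x)$, so $L$ precedes $L'$ in $W(x,y)$. Thus $W(x,y)$ consists of $W_x$ followed by the reverse of $W_y$.

For nonempty $W_x$, let $\ell_x$ be its last sign. Let $t_x$ be half its first sign plus the sum of the values of its internal turns. These turns have the same regions in $W(x,y)$ as in $W(x,z)$, so $t_x$ is well defined.

If $W_x$ and $W_y$ are nonempty, their junction is a turn exactly when $\ell_x=\ell_y$. Its regions are then $O_x=\bigcup_{L\in W_x}L(x)$ and $O_y=\bigcup_{L\in W_y}L(y)$. Let $\kappa(x,y)$ be the value of this turn, or $0$ if there is no turn. Then
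$$r(x,y)=t_x-t_y+\kappa(x,y).$$

Suppose all three sets are nonempty. The required sum is $\kappa(x,y)+\kappa(y,z)+\kappa(z,x)$. If $\ell_x,\ell_y,\ell_z$ are not all equal, exactly one term is nonzero. If they are all equal, the terms compare three distinct elements $O_x,O_y,O_z$ of a linear order cyclically, so they do not all have the same sign. In both cases the sum is $\pm1$.

Suppose instead that one set is empty, say $W_y$. Then $r(x,y)=t_x+\ell_x/2$ and $r(y,z)=-t_z-\ell_z/2$. The required sum is
$$\tfrac12(\ell_x-\ell_z)+\kappa(z,x).$$
One of these two terms is $\pm1$ and the other is $0$. ∎

**Proof of Proposition 4.1.** Call $x,y\in Y$ equivalent if no wall separates them. The function $r$ depends only on equivalence classes. For distinct classes, put $[x]<[y]$ when $r(x,y)>0$.

Exactly one of $[x]<[y]$ and $[y]<[x]$ holds, since $r$ is antisymmetric with odd values. A 3-cycle would give a sum of at least $3$ in Lemma 4.4. So we have a linear order on the classes. By (5), $y\succ x$ implies $r(x,y)=1$, and hence $[x]<[y]$.

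Now give the elements of $\mathcal O\sqcup X$ independent uniform labels in $[0,1]$. Almost surely the labels are distinct. Order $\mathcal O$ by its labels. Order the elements $(g,i)\in X$ by their classes $[gx_i]$, breaking ties by the labels on $X$.

Each comparison depends on finitely many labels, so it is measurable. The construction is equivariant, and the law of the labels is $\pi$-invariant. ∎

## 5. Proofs of Theorem B and the corollaries

**Proposition 5.1.** *Let $G$ be a countable group, and let $X=G\times\{1,\dots,m\}$ carry an invariant random order. Let $(\zeta_a)_{a\in X}$ be a fixed $G$-equivariant family in $\ell^2(X)$. Suppose that almost surely $\zeta_a-\delta_a$ is supported on $\{b:b<a\}$ for all $a$. Then the $\zeta_a$ span a dense subspace of $\ell^2(X)$.*

**Proof.** Let $V$ be their closed span. It is $G$-invariant and does not depend on the order. Given the order, let $V_{<a}$ be the closed span of the $\zeta_b$ with $b<a$. Put
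$$w_a=\zeta_a-\operatorname{pr}_{V_{<a}}\zeta_a.$$
Every vector in $V_{<a}$ has zero $a$-coordinate. So the $a$-coordinate of $w_a$ is $1$, and $w_a\ne0$. If $b<a$, then $w_b\in V_{<a}$, so $w_b\perp w_a$. Thus the vectors $e_a=w_a/\|w_a\|$ form an orthonormal family in $V$.

They depend measurably on the order. Indeed, exhaust $X$ by finite sets $X_k$. Then $\operatorname{pr}_{V_{<a}}$ is the strong limit of the projections onto $\operatorname{span}\{\zeta_b:b\in X_k,\ b<a\}$, and each of these depends on finitely many comparisons.

Set $\mu(a,b)=\mathbb E|\langle e_a,\delta_b\rangle|^2$. Then $\sum_b\mu(a,b)=1$. Invariance of the law gives $\mu(ga,gb)=\mu(a,b)$. By Bessel's inequality,
$$\begin{aligned}
\sum_{j=1}^m\|\operatorname{pr}_V\delta_{(1,j)}\|^2
&\ge\sum_{i,j}\sum_{g\in G}\mu\big((g,i),(1,j)\big)\\
&=\sum_{i,j}\sum_{g\in G}\mu\big((1,i),(g^{-1},j)\big)=m.
\end{aligned}$$
Each term on the left is at most $1$. So every $\delta_{(1,j)}$ lies in $V$, and invariance gives $V=\ell^2(X)$. ∎

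We use two standard facts from [L2, Chapters 1, 6 and 8].

- If right multiplication by a matrix in $M_m(\mathbb C\pi)$ has dense image in $\ell^2(\pi)^m$, then it is also injective, and the matrix is invertible over $\mathcal U(\pi)$.
- Modules over $\mathcal U(\pi)$ have a nonnegative dimension, additive in short exact sequences, with $\dim\mathcal U(\pi)=1$ and $b_j^{(2)}(M)=\dim H_j(\mathcal U(\pi)\otimes_{\mathbb Z\pi}C_*(\tilde M))$.

**Proof of Theorem B.** (a)⇒(b). Let $A$ be $\omega$-negative with respect to $x_1,\dots,x_m$, and take the random order of Proposition 4.1. Write $A_{ij}=\sum_gA_{ij}(g)\,g$. Right multiplication by $I+A$ sends $\delta_{(h,i)}$ to
$$\zeta_{(h,i)}=\delta_{(h,i)}+\sum_{j,g}A_{ij}(g)\,\delta_{(hg,j)}.$$
If $A_{ij}(g)\ne0$, then $hx_i\succ hgx_j$, so $(hg,j)<(h,i)$. By Proposition 5.1 the image is dense. Hence $I+A$ is invertible over $\mathcal U(\pi)$.

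(b)⇒(c). The inclusion $\mathbb Z\pi\to\mathcal U(\pi)$ factors through $\Lambda_\omega$.

(c)⇒(d) is immediate.

(d)⇒(a). A null-homotopic closed transversal lifts to a loop in $\tilde M$, so $x\succ x$ for some $x$. Then $(-1)$ is $\omega$-negative and $\Lambda_\omega=0$. ∎

**Proof of Corollary C.** By Theorem B, we can apply Theorem A with $R=\mathcal U(\pi)$. For the resulting complex, additivity of dimension gives
$$\sum_{j=0}^k(-1)^{k-j}\big(c_j(\omega)-b_j^{(2)}(M)\big)=\dim\operatorname{im}d_{k+1}\ge0.$$
Adding two consecutive inequalities gives $c_k(\omega)\ge b_k^{(2)}(M)$.

If $M$ is oriented and $n=4k$, Atiyah's $L^2$-index theorem [At] expresses $\operatorname{sign}M$ as the difference of the von Neumann dimensions of the self-dual and anti-self-dual $L^2$-harmonic $2k$-forms on $\tilde M$. So $|\operatorname{sign}M|\le b_{2k}^{(2)}(M)\le c_{2k}(\omega)$.

Finally, let $n\ge3$, and let $\omega$ be real-analytic, integrable and transverse to the zero section. Malgrange's theorem [Ma] says that an integrable holomorphic germ whose zero set has codimension at least three equals $u\,df$, with $u$ a unit. It applies to the complexification of $\omega$ at a zero $p$, since that zero is isolated.

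Normalize $u(p)=1$. On real points, $d(\operatorname{Re}f)=\operatorname{Re}(1/u)\,\omega$, and transversality makes the critical point of $\operatorname{Re}f$ nondegenerate. Together with the Frobenius theorem away from the zeros, this shows that $\omega$ is an integrable Morse form.

Removing the zeros does not change $\pi_1$, since $n\ge3$. Haefliger's theorem [H], which does not require compactness, applies to the analytic foliation on their complement and gives (a). ∎

**Proof of Corollary D.** Pass to a double cover if necessary, so that the foliation is co-oriented. It still has no null-homotopic closed transversal, and it is defined by an integrable form without zeros. Apply Corollary C, and use that $L^2$-Betti numbers and the signature are multiplicative under finite covers. ∎
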